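\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\cost}{cost}

\title{On the polytopality of the $2$-associahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Forbidding $k+1$ pairwise crossing diagonals in a convex $n$-gon gives rise to a simplicial sphere, which Jonsson conjectured in 2003 to be the boundary of a polytope. For $k=2$, this was known up to $n=10$. We prove it for $k=2$ and every $n$, with explicit inequalities, using weighted sums that resemble the row and column vectors of the alt $\nu$-Tamari lattices.
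\end{abstract}

\maketitle

\section{Introduction}

The associahedron is a simple polytope whose faces encode the sets of non-crossing diagonals of a convex polygon. A natural relaxation, going back to Capoyleas and Pach~\cite{CP92}, allows crossings but forbids $k+1$ diagonals that cross pairwise. The maximal such sets are called $k$-triangulations. They all have the same size and are related by flips~\cite{Nak00,DKM02}. Jonsson showed that they are the facets of a simplicial sphere $\Delta_k(n)$, once the edges common to all of them are removed. This sphere is the multiassociahedron, or $k$-associahedron, and he conjectured in 2003 that it is polytopal; see~\cite{CS22} for the history. Multiassociahedra are subword complexes~\cite{Stu11,PP12,CLS14}, so the conjecture is also an instance of a question of Knutson and Miller~\cite[Question~6.4]{KM04}.

Apart from $k=1$ and $n\le 2k+3$~\cite{PS09}, polytopal realizations have been found one case at a time. Bokowski and Pilaud realized $\Delta_2(8)$~\cite{BP09}, and Crespo Ruiz and Santos realized $\Delta_2(9)$, $\Delta_2(10)$ and $\Delta_3(10)$ using rigidity theory~\cite{CS22}. The weaker problem of finding a complete simplicial fan was solved for $n\le 2k+4$ by Bergeron, Ceballos and Labb\'e~\cite{BCL15}. For $k=2$, candidate fans were proposed in~\cite{Man18,CS22,Cre23} and checked by computer for $n\le 13$. To our knowledge, not even a fan was known for all $n$, for any fixed $k\ge2$.

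In a different direction, Ceballos and Chenevi\`ere~\cite{CC23} introduced the alt $\nu$-Tamari lattices. Their elements are $(\delta,\nu)$-trees, which are maximal sets of lattice points without an incompatible pair in a certain shape. The main tool of~\cite{CC23} is that such a tree can be rebuilt from its row vector, or from its column vector, by a greedy procedure called flushing.

In this paper, we study forbidden triples in the same shapes, and prove Jonsson's conjecture for $k=2$ and all $n$ (Theorem~\ref{thm:main}). The polytope is easy to write down. Fix $q\ge 64^{n-2}$, and consider the vectors $z=(z_{ab})_{1\le a<b\le n}$ of the form
\begin{equation}\label{eq:intro}
z_{ab}=4^{\,b-a}-(u_a+v_b)-q^{\,b-a}(u'_a+v'_b),\qquad u,v,u',v'\in\R^n.
\end{equation}
Those which are non-negative, and vanish whenever $a$ and $b$ are at cyclic distance at most two, form a simple polytope dual to $\Delta_2(n)$. For a hexagon, the reader can eliminate $u,v,u',v'$ by hand and find the triangle
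\[
q\,z_{14}+(1+q)^2z_{25}+q\,z_{36}=36(q-4)^2,\qquad z_{14},z_{25},z_{36}\ge0.
\]
Its vertices are the three $2$-triangulations, each of which omits one long diagonal. The construction works on every shape of~\cite{CC23}, where it gives a polytopal complex (Corollary~\ref{cor:complex}). For forbidden pairs, such complexes were constructed in~\cite{CPS19,Ceb24}.

The normal vectors in~\eqref{eq:intro} are, up to scaling, a special case of those proposed by Crespo Ruiz~\cite{Cre23}. Obtaining a polytope from a rigidity matrix by perturbing the right-hand sides is an idea of Rote, Santos and Streinu~\cite{RSS03}, brought to multitriangulations in~\cite{PS09,CS22}. Our contribution is the choice of parameters and right-hand sides, and the proof that they work. This proof passes from the lattice points of a shape to its boxes. There, weighted row and column vectors become ordinary ones, forbidden triples become a condition on incompatible pairs, and an extremal argument applies.

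\section{The multiassociahedron}

\subsection{On polygons}

Label the vertices of a convex polygon by $1,\dots,n$ in cyclic order, and call every pair of vertices an \emph{edge}. A \emph{$j$-crossing} consists of edges $\{a_1,b_1\},\dots,\{a_j,b_j\}$ with
\[
a_1<\dots<a_j<b_1<\dots<b_j.
\]
Let $n\ge 2k+1$. A \emph{$k$-triangulation} is a maximal set of edges with no $(k+1)$-crossing. An edge is \emph{short} if its endpoints are at cyclic distance at most $k$, and \emph{relevant} otherwise. The $kn$ short edges lie in no $(k+1)$-crossing, so they belong to every $k$-triangulation.

\begin{definition}
The \emph{$k$-associahedron} $\Delta_k(n)$ is the simplicial complex of the sets of relevant edges with no $(k+1)$-crossing.
\end{definition}

\begin{theorem}[\cite{Nak00,DKM02}, see also \cite{PS09}]\label{thm:flips}
Every $k$-triangulation $T$ of the $n$-gon has $k(2n-2k-1)$ edges. For every relevant edge $e\in T$, there is exactly one other $k$-triangulation containing $T\setminus\{e\}$.
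\end{theorem}

\subsection{On $(\delta,\nu)$-shapes}

Let $\nu$ be a path of north and east steps from $(0,0)$ to $(w,h)$, with $w,h\ge1$. We write $\nu=(\nu_0,\dots,\nu_h)$, where $\nu_i$ counts the east steps at height $i$. Let $\delta=(\delta_1,\dots,\delta_h)$ be an integer vector with $0\le\delta_i\le\nu_i$. In coordinates, the shape introduced in~\cite{CC23} is
\[
L_{\delta,\nu}=\Big\{(x,y)\in\Z^2:\ 0\le y\le h,\quad \sum_{i>y}(\nu_i-\delta_i)\le x\le w-\sum_{i>y}\delta_i\Big\}.
\]
Its rows are nested intervals that grow with the height. When $\delta_i=\nu_i$ for all $i$, we get the set $L_\nu$ of lattice points of the Ferrers diagram above $\nu$.

\begin{definition}
A \emph{$j$-chain} consists of points $(x_1,y_1),\dots,(x_j,y_j)$ of $L_{\delta,\nu}$ such that
\[
x_1<\dots<x_j,\qquad y_1<\dots<y_j,\qquad (x_j,y_1)\in L_{\delta,\nu}.
\]
A subset of $L_{\delta,\nu}$ is \emph{free} if it contains no $3$-chain. A \emph{$(2,\delta,\nu)$-tree} is a maximal free set.
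\end{definition}

The condition on $(x_j,y_1)$ says that the bounding rectangle of the chain fits in the shape. The $2$-chains are the incompatible pairs of~\cite{CC23}. For Ferrers diagrams, the maximal free sets are the $(2,\nu)$-trees of~\cite{CPS20}.

\begin{remark}\label{rem:embedding}
As observed in~\cite{CC23}, the shape $L_{\delta,\nu}$ lies in $L_{\check\nu}$ for $\check\nu=(w-\sum_i\delta_i,\delta_1,\dots,\delta_h)$. Their rows have the same right ends. Therefore, points of $L_{\delta,\nu}$ form a chain in $L_{\delta,\nu}$ if and only if they form a chain in $L_{\check\nu}$.
\end{remark}

\begin{remark}\label{rem:staircase}
For the staircase $\nu=(NE)^{n-2}$ we have $L_\nu=\{(x,y):0\le x\le y\le n-2\}$. The map $(x,y)\mapsto\{x+1,y+2\}$ is a bijection onto the edges of the $n$-gon, under which $j$-chains correspond to $j$-crossings. The maximal free sets are then the $2$-triangulations.
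\end{remark}

Replacing points by cells turns $L_{\delta,\nu}$ into a stack polyomino, so Jonsson's purity theorem applies. For the staircase, the statement is already part of Theorem~\ref{thm:flips}.

\begin{theorem}[\cite{Jon05}]\label{thm:pure}
For fixed $\delta$ and $\nu$, all $(2,\delta,\nu)$-trees have the same number of elements.
\end{theorem}

\section{Row and column vectors}

\subsection{Weighted row and column vectors}

From now on, we fix a real number
\[
q\ge 8^{\,w+h}.
\]
The \emph{level} of a point is $\ell(x,y)=y-x$. A \emph{filling} of a finite set $L\subset\Z^2$ is a function $f\colon\Z^2\to\R$ that vanishes outside $L$. Its \emph{row vector}, \emph{column vector} and \emph{cost} are
\[
r(f)=\Big(\sum_x f(x,y)\Big)_y,\qquad c(f)=\Big(\sum_y f(x,y)\Big)_x,\qquad \cost(f)=\sum_p4^{\ell(p)}f(p).
\]
For the indicator function of a $(\delta,\nu)$-tree, the first two are the vectors of~\cite{CC23}, up to subtracting one from each entry and reordering the columns. To handle $3$-chains we need twice as much data.

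\begin{definition}
The \emph{weighted row vector} and \emph{weighted column vector} of $f$ are $r(q^\ell f)$ and $c(q^\ell f)$. A \emph{stress} is a filling $f$ of $L_{\delta,\nu}$ for which $r(f)$, $c(f)$, $r(q^\ell f)$ and $c(q^\ell f)$ are all zero.
\end{definition}

The following inequality is the core of the paper.

\begin{proposition}\label{prop:cost}
Let $f$ be a non-zero stress. If the set $\{p:f(p)<0\}$ is free, then $\cost(f)>0$.
\end{proposition}

Before proving it, we record the analogue of the reconstruction results of~\cite{CC23} that it implies.

\begin{corollary}\label{cor:reconstruct}
No non-zero stress has free support. Moreover, a non-negative filling of $L_{\delta,\nu}$ with free support is determined, among such fillings, by its ordinary and weighted row and column vectors.
\end{corollary}

\begin{proof}
Suppose that $f\neq0$ is a stress with free support, or the difference of two non-negative fillings with free supports and the same four vectors. Then Proposition~\ref{prop:cost} applies to both $f$ and $-f$, whose costs cannot both be positive.
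\end{proof}

The proof of Proposition~\ref{prop:cost} takes four lemmas. By Remark~\ref{rem:embedding}, we may assume that the shape is a Ferrers diagram $L_\nu$. For the rest of this section, $f$ is a non-zero stress on $L_\nu$ whose negative entries contain no $3$-chain, and we set
\[
\omega=q^\ell f.
\]
The filling $\omega$ has the same signs as $f$, and its rows and columns add up to zero.

\subsection{From points to boxes}

We name each unit box of the Ferrers diagram after its southwest corner. Thus, a \emph{box} is a pair $(x,y)$ with $x\ge0$, $0\le y<h$ and $(x+1,y)\in L_\nu$. There are at most $wh$ boxes, and their levels lie between $1-w$ and $h-1$. If $(x,y)$ is a box, then so is $(x',y')$ whenever $0\le x'\le x$ and $y\le y'<h$. We then say that $(x',y')$ is \emph{northwest} of $(x,y)$, and write $(x',y')\succeq(x,y)$. We use $\succ$ when the two boxes are distinct.

For $(x,y)\in\Z^2$, define
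\[
\chi(x,y)=\sum_{a\le x,\ b\le y}\omega(a,b),\qquad J(x,y)=q^{\,x-y}\chi(x,y).
\]
By inclusion-exclusion,
\begin{equation}\label{eq:fJ}
f(x,y)=J(x,y)-q\,J(x-1,y)-q^{-1}J(x,y-1)+J(x-1,y-1).
\end{equation}

\begin{lemma}\label{lem:boxes}
The function $J$ is a non-zero filling of the set of boxes. It satisfies $r(J)=0$, $c(J)=0$ and
\[
\cost(f)=-\frac{(q-4)^2}{4q}\,\cost(J).
\]
\end{lemma}

\begin{proof}
Suppose that $(x,y)$ is not a box. If $x<0$ or $y<0$, every term of $\chi(x,y)$ is zero. If $y\ge h$, then $\chi(x,y)$ is a sum of entire columns of $\omega$. In the remaining case, no row at height at most $y$ extends beyond $x$, and $\chi(x,y)$ is a sum of entire rows of $\omega$. Hence $J$ vanishes outside the boxes. It is non-zero by~\eqref{eq:fJ}.

Summing~\eqref{eq:fJ} along a row, and along a column, gives
\[
0=(1-q)\,r(J)_y+(1-q^{-1})\,r(J)_{y-1},\qquad
0=(1-q^{-1})\,c(J)_x+(1-q)\,c(J)_{x-1}.
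\]
Since $r(J)_{-1}=c(J)_{-1}=0$, both vectors vanish by induction. Finally, multiplying~\eqref{eq:fJ} by $4^{y-x}$ and summing over $\Z^2$ gives $\cost(f)=(2-q/4-4/q)\cost(J)$.
\end{proof}

We must therefore prove that $\cost(J)<0$. As the level increases towards the northwest, we will show that every positive entry of $J$ is compensated, up to a small error, by negative entries to its northwest.

\subsection{Flushing low boxes}

For a box $P=(x,y)$, we add up $\omega$ westwards from its southwest corner, and northwards from its northeast corner:
\begin{equation}\label{eq:alphabeta}
\begin{aligned}
\alpha(P)&=\sum_{a\le x}\omega(a,y)=\chi(x,y)-\chi(x,y-1),\\
\beta(P)&=\sum_{b>y}\omega(x+1,b)=\chi(x,y)-\chi(x+1,y).
\end{aligned}
\end{equation}
The last equality holds because column $x+1$ of $\omega$ adds up to zero. We say that $P$ is \emph{low} if $\alpha(P)<0$ and $\beta(P)<0$.

The next lemma is the only place where the absence of negative $3$-chains is used. It concerns two low boxes that form an incompatible pair, as in Figure~\ref{fig:low}.

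\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=0.65]
\fill[blue!15] (2,1) rectangle (3,2);
\fill[blue!15] (5,4) rectangle (6,5);
\fill[orange!30] (2,4) rectangle (3,5);
\begin{scope}
\clip (0,0)--(3,0)--(3,1)--(6,1)--(6,3)--(7,3)--(7,6)--(0,6)--cycle;
\draw[gray!50] (0,0) grid (7,6);
\end{scope}
\draw[thick] (0,0)--(3,0)--(3,1)--(6,1)--(6,3)--(7,3)--(7,6)--(0,6)--cycle;
\draw[red,very thick] (0,1)--(2,1) (6,5)--(6,6);
\foreach \a/\b in {0/1,1/1,2/1,6/5,6/6}{\fill[red] (\a,\b) circle (0.12);}
\foreach \a in {3,4,5}{\foreach \b in {2,3,4}{\draw[fill=white] (\a,\b) circle (0.12);}}
\node at (2.5,1.5) {\small$P$};
\node at (5.5,4.5) {\small$P'$};
\node at (2.5,4.5) {\small$P''$};
\end{tikzpicture}
\caption{Each of the two red segments contains a negative entry of $\omega$. A negative entry at a white point would complete a $3$-chain.}
\label{fig:low}
\end{figure}

\begin{lemma}\label{lem:pair}
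Let $P=(x,y)$ and $P'=(x',y')$ be low boxes such that $x<x'$, $y<y'$ and $(x',y)$ is a box. Then
\begin{enumerate}
\item $\omega(i,j)\ge0$ whenever $x<i\le x'$ and $y<j\le y'$;
\item the box $P''=(x,y')$ is low.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\alpha(P)<0$, we have $\omega(a,y)<0$ for some $a\le x$. Since $\beta(P')<0$, we have $\omega(x'+1,b)<0$ for some $b>y'$. Moreover, $(x'+1,y)\in L_\nu$ because $(x',y)$ is a box. For $(i,j)$ as in~(1), the points $(a,y)$, $(i,j)$, $(x'+1,b)$ thus form a $3$-chain, and so $\omega(i,j)\ge0$. It follows that
\[
\alpha(P'')=\alpha(P')-\sum_{x<i\le x'}\omega(i,y')<0,\qquad
\beta(P'')=\beta(P)-\sum_{y<j\le y'}\omega(x+1,j)<0.\qedhere
\]
\end{proof}

In other words, a low box can be pushed up to the row of any higher low box that is incompatible with it. We now flush a low box as high as possible below a given row. A set $Z$ of boxes is called \emph{balanced} if $\sum_{P\in Z}J(P)=0$.

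\begin{lemma}\label{lem:flush}
Let $P=(x_0,y_0)$ be a box whose southeast corner satisfies $\omega(x_0+1,y_0)<0$. Then $P$ belongs to a balanced set $Z$ in which every low box $P'$ satisfies $P'\succeq P$.
\end{lemma}

\begin{proof}
If there is no low box strictly below $P$ in its column, we take this column as $Z$. It is balanced by Lemma~\ref{lem:boxes}.

Otherwise, among the low boxes $(x,y)$ with $x\le x_0$ and $y<y_0$, choose one with $y$ maximal. Column $x_0$ contains a low box at height at most $y$, so $(x_0,y)$ is a box. Let $(s,y)$ be the rightmost box at height $y$, so that $s\ge x_0$, and set
\[
Z=\{\text{boxes }(x',y'):\ x'\le s,\ y'>y\}.
\]
This set contains $P$. All the boxes at height at most $y$ lie in the columns $0,\dots,s$. Hence $Z$ is obtained from a union of entire columns by removing entire rows, and it is balanced by Lemma~\ref{lem:boxes}.

Let $P'=(x',y')$ be a low box in $Z$, and suppose that $x'>x_0$. Then $x<x'$, $y<y'$, and $(x',y)$ is a box because $x'\le s$. By Lemma~\ref{lem:pair}~(2) the box $(x,y')$ is low, and the maximality of $y$ forces $y'\ge y_0$. We now have
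\[
x<x_0+1\le x'\qquad\text{and}\qquad y<y_0\le y'.
\]
Lemma~\ref{lem:pair}~(1) gives $\omega(x_0+1,y_0)\ge0$, against our assumption. Therefore $x'\le x_0$. Since $P'$ is low and $y'>y$, the maximality of $y$ again forces $y'\ge y_0$. Thus $P'\succeq P$.
\end{proof}

\subsection{The cost of a stress}

After multiplying $f$ by a positive scalar, we may assume that $\max|J|=1$. We write $J^+=\max(J,0)$ and $J^-=\max(-J,0)$.

\begin{lemma}\label{lem:estimate}
Every box $P$ satisfies
\[
J^+(P)\le\sum_{P'\succ P}J^-(P')+\frac{3wh}{q}.
\]
\end{lemma}

\begin{proof}
For any box $(x,y)$, Equations~\eqref{eq:alphabeta} and~\eqref{eq:fJ} give
\begin{align*}
q^{\,x-y}\alpha(x,y)&=J(x,y)-q^{-1}J(x,y-1),\\
q^{\,x-y}\beta(x,y)&=J(x,y)-q^{-1}J(x+1,y),\\
q^{-1}f(x+1,y)&=-J(x,y)+q^{-1}J(x+1,y)+q^{-1}J(x,y-1)-q^{-2}J(x+1,y-1).
\end{align*}
Since $|J|\le1$, a box with $J<-1/q$ is low, and a box with $J>3/q$ has a negative entry of $\omega$ at its southeast corner.

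If $J(P)\le3/q$ there is nothing to prove. Otherwise, Lemma~\ref{lem:flush} provides a balanced set $Z$ containing $P$, and
\[
J^+(P)\le\sum_{P'\in Z}J^+(P')=\sum_{P'\in Z}J^-(P').
\]
The box $P$ contributes zero to the last sum. The boxes of $Z$ that are not northwest of $P$ are not low, so each of them contributes at most $1/q$. There are at most $wh$ of these.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
For a fixed box $P'$, we have
\[
\sum_{P\preceq P'}4^{\ell(P)}\le4^{\ell(P')}\sum_{i,j\ge0}4^{-i-j}=\frac{16}{9}\,4^{\ell(P')},
\qquad\text{and so}\qquad
\sum_{P\prec P'}4^{\ell(P)}\le\frac79\,4^{\ell(P')}.
\]
Taking $P'=(0,h-1)$ shows that the sum of $4^{\ell(P)}$ over all boxes is at most $\frac{16}{9}4^{h-1}$. We multiply the inequality of Lemma~\ref{lem:estimate} by $4^{\ell(P)}$ and sum over $P$, to get
\[
\cost(J^+)\le\frac79\cost(J^-)+\frac{3wh}{q}\cdot\frac{16}{9}\,4^{h-1}.
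\]
The entries of $J$ add up to zero and $\max|J|=1$, so the entries of $J^-$ add up to at least one. Hence $\cost(J^-)\ge4^{1-w}$, and
\[
-\cost(J)=\cost(J^-)-\cost(J^+)\ge\frac29\,4^{1-w}\Big(1-\frac{3wh\,4^{w+h}}{2q}\Big).
\]
This is positive, because $4wh\le2^{w+h}$ and $q\ge8^{w+h}$. By Lemma~\ref{lem:boxes}, we conclude that $\cost(f)>0$.
\end{proof}

\section{Polytopal realizations}

We can now turn Proposition~\ref{prop:cost} into our main result.

\begin{theorem}\label{thm:main}
Let $n\ge6$ and $q\ge64^{n-2}$. Let $\mathcal A_n$ be the set of non-negative vectors of the form~\eqref{eq:intro} that vanish on the $2n$ short edges. Then $\mathcal A_n$ is a simple polytope of dimension $2n-10$, and
\[
\tau\longmapsto\{z\in\mathcal A_n:\ z_e=0\text{ for all }e\in\tau\}
\]
is an anti-isomorphism from the face poset of $\Delta_2(n)$ to the poset of non-empty faces of $\mathcal A_n$. In particular, $\Delta_2(n)$ is the boundary complex of a simplicial polytope, namely the polar of $\mathcal A_n$.
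\end{theorem}

We deduce it from Propositions~\ref{prop:vertices} and~\ref{prop:faces} below, which hold for every shape $L_{\delta,\nu}$.

\begin{remark}
After rescaling the inequalities and the variables, the normal vector of the edge $\{a,b\}$ has entries $(1,q^{n+1-b})$ in the variables $(u'_a,u_a)$, and $(1,q^a)$ in the variables $(v'_b,v_b)$. These are the rows of the bipartite rigidity matrix of~\cite{Cre23} for the parameters $t_i=t'_i=q^i$, which explains the word stress. Crespo Ruiz conjectures that all increasing parameters give a fan. We only treat these geometric progressions, and we have not optimized the bound on $q$.
\end{remark}

\begin{remark}
We make no claim for $k\ge3$. The obvious generalization uses the row and column vectors of $q^{i\ell}f$ for $0\le i<k$. This is bipartite rigidity along the moment curve, which does not even give a fan when $k=3$ and $n\ge12$, or when $k\ge4$ and $n\ge2k+4$~\cite{Cre23}.
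\end{remark}

\subsection{Trees and vertices}

Let $L=L_{\delta,\nu}$, and let $S\subseteq\R^L$ be the vector space of stresses. Throughout this section, \emph{tree} stands for $(2,\delta,\nu)$-tree.

\begin{lemma}\label{lem:basis}
For every tree $T$, the restriction map $S\to\R^{L\setminus T}$ is an isomorphism.
\end{lemma}

\begin{proof}
The map is injective by Corollary~\ref{cor:reconstruct}. It remains to show that $\dim S\ge|L\setminus T|$.

Let $T_0$ consist of the two top rows of $L$, together with the two rightmost points of every other row (or its only point). The first point of a $3$-chain has at least two rows above it and two points of $L$ to its right, so it is not in $T_0$. Hence $T_0$ is free, and $|T_0|\le|T|$ by Theorem~\ref{thm:pure}.

If $(x,y)\in L\setminus T_0$, then the nine points $(x+i,y+j)$ with $0\le i,j\le2$ belong to $L$. Put the value $\lambda_i\mu_j$ at $(x+i,y+j)$ and zero elsewhere, where
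\[
(\lambda_0,\lambda_1,\lambda_2)=(1,-1-q,q),\qquad(\mu_0,\mu_1,\mu_2)=(q,-1-q,1).
\]
This is a stress, since $\sum\lambda_i=\sum\lambda_iq^{-i}=0$ and $\sum\mu_j=\sum\mu_jq^j=0$. The lexicographically smallest point of its support is $(x,y)$, so these stresses are linearly independent. Therefore $\dim S\ge|L\setminus T_0|\ge|L\setminus T|$.
\end{proof}

Let $H\subseteq\R^L$ be the affine space of all functions of the form
\[
z(x,y)=4^{\,y-x}-(u_x+v_y)-q^{\,y-x}(u'_x+v'_y),
\]
and define the polyhedron
\[
Q=\{z\in H:\ z(p)\ge0\text{ for all }p\in L\}.
\]
By the definition of a stress, the direction of $H$ is the orthogonal complement of $S$. Thus
\begin{equation}\label{eq:H}
H=\{z\in\R^L:\ \langle z,f\rangle=\cost(f)\text{ for all }f\in S\}.
\end{equation}
For $\sigma\subseteq L$, we denote by $Q_\sigma$ the face of $Q$ on which $z(p)=0$ for all $p\in\sigma$.

\begin{proposition}\label{prop:vertices}
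For every tree $T$, the polyhedron $Q$ has a simple vertex $z_T$ whose set of zero coordinates is exactly $T$. The faces containing $z_T$ are the $Q_\tau$ with $\tau\subseteq T$. Such a face has dimension $|T|-|\tau|$, and $\tau$ is the set of coordinates that vanish identically on it.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basis}, for each $p\in L\setminus T$ there is a unique stress $f_p$ supported on $T\cup\{p\}$ with $f_p(p)=1$, and these stresses form a basis of $S$. By~\eqref{eq:H}, the space $H$ is defined by the equations
\[
z(p)=\cost(f_p)-\sum_{t\in T}f_p(t)\,z(t),\qquad p\in L\setminus T.
\]
So the values $z(t)$ with $t\in T$ are affine coordinates on $H$. Let $z_T$ be their origin. The negative entries of $f_p$ lie in the free set $T$, and Proposition~\ref{prop:cost} gives $z_T(p)=\cost(f_p)>0$ for all $p\in L\setminus T$. Hence, in a neighborhood of $z_T$, the polyhedron $Q$ coincides with the non-negative orthant of these coordinates. All the statements follow.
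\end{proof}

\subsection{Flips and bounded faces}

Two trees are related by a \emph{flip} if they differ in exactly one element. A free set $\sigma$ is \emph{interior} if, for every tree $T\supseteq\sigma$ and every $p\in T\setminus\sigma$, some tree other than $T$ contains $T\setminus\{p\}$.

\begin{proposition}\label{prop:faces}
If $\sigma$ is interior, then $Q_\sigma$ is a simple polytope. The map $\tau\mapsto Q_\tau$ is an anti-isomorphism from the poset of free sets containing $\sigma$ to the poset of non-empty faces of $Q_\sigma$.
\end{proposition}

\begin{proof}
Let $T\supseteq\sigma$ be a tree. By Proposition~\ref{prop:vertices}, the edges of $Q_\sigma$ at $z_T$ are the $Q_{T\setminus\{p\}}$ with $p\in T\setminus\sigma$. Since $\sigma$ is interior, each of them contains a second vertex $z_{T'}$, where $T'\supseteq\sigma$ is another tree. The edge is therefore the segment from $z_T$ to $z_{T'}$.

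The polyhedron $Q_\sigma$ is pointed, so the graph formed by its vertices and bounded edges is connected. It follows that all its vertices are of the form $z_T$ with $T\supseteq\sigma$, and that all its edges are bounded. A pointed polyhedron without unbounded edges is a polytope. Finally, every non-empty face contains a vertex, and every free set lies in a tree. The remaining claims now follow from Proposition~\ref{prop:vertices}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the staircase of Remark~\ref{rem:staircase}, for which $8^{w+h}=64^{n-2}$. The change of coordinates $z_{ab}=4\,z(a-1,b-2)$ identifies $H$ with the space of vectors of the form~\eqref{eq:intro}. It identifies $Q_\sigma$ with $\mathcal A_n$, where $\sigma$ is the set of short edges. This set is interior by Theorem~\ref{thm:flips}, and the free sets containing it are the sets $\sigma\cup\tau$ with $\tau\in\Delta_2(n)$. We conclude by Proposition~\ref{prop:faces}. By Proposition~\ref{prop:vertices}, the dimension is $(4n-10)-2n=2n-10$.
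\end{proof}

\begin{corollary}\label{cor:complex}
For every $\delta$ and $\nu$, the flip graph of the $(2,\delta,\nu)$-trees is the edge graph of a polytopal complex whose cells are simple polytopes.
\end{corollary}

\begin{proof}
A free set that contains an interior set is interior. By Proposition~\ref{prop:faces}, the polytopes $Q_\sigma$ with $\sigma$ interior thus form a family of faces of $Q$ that is closed under taking non-empty faces. This is a polytopal complex. Its vertices correspond to the trees, and its edges to the intersections of two trees related by a flip.
\end{proof}

We end with the consequence for subword complexes. For a Coxeter element $c$, let $\mathbf c$ be a reduced word for $c$, and let $\mathbf w_\circ(\mathbf c)$ be the $\mathbf c$-sorting word of the longest element $w_\circ$.

\begin{corollary}
In type $A_m$, let $\mathbf u$ be a subword of $\mathbf c^2\mathbf w_\circ(\mathbf c)$ that contains a reduced word for $w_\circ$. Then the subword complex of $\mathbf u$ and $w_\circ$ is polytopal.
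\end{corollary}

\begin{proof}
For every $c$, the subword complex of $\mathbf c^2\mathbf w_\circ(\mathbf c)$ and $w_\circ$ is isomorphic to $\Delta_2(m+5)$~\cite{CLS14}. The subword complex of $\mathbf u$ is the link of the face formed by the deleted letters. Links in the boundary of a simplicial polytope are polytopal, so the result follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
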